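\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\noindent{\it #1.} }{\hfill$\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{\bf Generic non-existence of solitons outside spectral gaps \\
for the Gross--Pitaevskii equation \\ with a multi-dimensional periodic potential}
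\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solitons of the Gross--Pitaevskii equation with a periodic potential are known to exist in spectral gaps. In two or more dimensions, it has been conjectured that no well-localized solutions exist in the spectrum. We prove this conjecture in every dimension for generic smooth potentials, in the sense of both category and probability, and simultaneously for all frequencies and all non-zero strengths of the potential. Away from a discrete set of threshold frequencies, all bounded solutions of finite mass are excluded. In two and three dimensions, we also prove that standing gap solitons are generically the only exponentially localized solutions which recur in time up to a phase and a lattice translation. Neither the potential nor the solution is assumed to be small, and no non-degeneracy condition is imposed.
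\end{abstract}

\section{Introduction}

Solitons in optical lattices and photonic crystals are modeled by localized solutions of the Gross--Pitaevskii equation
\begin{equation}
\label{GP} i E_t = -\Delta E - \epsilon W(x) E + \sigma |E|^2 E ,
\end{equation}
where $E : \R^N \times \R \to \mathbb{C}$ and the potential $W$ is periodic. Standing waves $E = U(x) e^{-i\lambda t}$ with $\lambda \in \R$ satisfy the elliptic problem
\begin{equation}
\label{stationary} \Delta U + \lambda U + \epsilon W(x) U = \sigma |U|^2 U .
\end{equation}
The spectrum of the operator $L = -\Delta - \epsilon W$ consists of bands. Suppose that $N \leq 3$, that $\lambda \notin \spec(L)$, and that either $\sigma < 0$, or $\sigma > 0$ and $\lambda > \inf\spec(L)$. Then (\ref{stationary}) has a non-zero exponentially decaying solution in $H^1(\R^N)$, called a gap soliton \cite{Pankov}.

For $N = 1$ and small $\epsilon$, Pelinovsky and Schneider \cite{PS} proved that gap solitons are described by the coupled-mode system. Their reduction fails for $N \geq 2$, where a small potential opens no gap. In \cite[Remark 4]{PS} they attributed this failure to a generic non-existence of solitons in the absence of gaps. Pankov \cite{Pankov} had conjectured that well-decaying solutions never exist for $\lambda \in \spec(L)$, and had verified this for $N = 1$. We prove the generic non-existence in all dimensions $N \geq 2$, for potentials of any size.

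\begin{assumption}
\label{assumption} The dimension $N \geq 2$ and the real number $\sigma \neq 0$ are fixed. The potential $W$ belongs to the Fr\'echet space $\cW = C^{\infty}(\T^N,\R)$, where $\T^N = \R^N/2\pi\Z^N$.
\end{assumption}

\begin{definition}
\label{def-negligible} A {\em Fourier subspace} of $\cW$ is the span of finitely many of the functions $\cos(n\cdot x)$, $\sin(n \cdot x)$, $n \in \Z^N$. A closed subset of $\cW$ is {\em thin} if, for some Fourier subspace $\cF$, it meets every translate of $\cF$ in a set of Lebesgue measure zero. A set is {\em negligible} if it is covered by countably many thin sets.
\end{definition}

A negligible set is of the first Baire category. By Fubini's theorem, it also has probability zero for every smooth random Fourier series whose coefficients are independent and have densities. This includes random real-analytic potentials.

\begin{definition}
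\label{def-regular} Let $L(k) = -(\nabla + ik)^2 - \epsilon W$ act on $L^2(\T^N)$. A number $\lambda \in \R$ is {\em regular} if, whenever it is an eigenvalue of $L(k)$ with $k \in \R^N$, the quadratic form of $e \cdot \nabla_k L(k)$ is definite on the eigenspace for some unit vector $e \in \R^N$. Otherwise $\lambda$ is a {\em threshold}.
\end{definition}

For a simple eigenvalue, the condition says that the group velocity is not zero. For every $W$ and $\epsilon$, a bounded interval contains only finitely many thresholds. Indeed, G\'erard and Nier \cite{GN} showed that the set $\{(k,\lambda) : \lambda \in \spec L(k)\}$ is a locally finite union of analytic manifolds, on each of which the multiplicity is constant and $\lambda$ is either constant or free of critical points. On a manifold of the second kind, differentiation along a suitable curve gives a vector $e$ for which the form is a non-zero multiple of the identity. The main result on the elliptic problem is the following.

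\begin{theorem}
\label{theorem-standing} Under Assumption \ref{assumption}, there is a negligible set $\mathcal{N} \subset \cW$ such that the following holds for all $W \notin \mathcal{N}$, all $\epsilon \neq 0$, and all $\lambda \in \spec(L)$.
\begin{itemize}
\item[(i)] If $\lambda$ is regular, then (\ref{stationary}) has no non-zero solution in $L^2(\R^N) \cap L^{\infty}(\R^N)$.
\item[(ii)] Whether or not $\lambda$ is regular, (\ref{stationary}) has no non-zero solution such that $|U(x)| \leq C e^{-\alpha|x|}$ for some $C,\alpha > 0$.
\end{itemize}
\end{theorem}

The solutions may be complex, so vortices are included. For $N \leq 3$, a solution in $H^1$ belongs to $H^2 \subset L^{\infty}$. For $\sigma > 0$ and $\lambda < \inf\spec(L)$, multiplication by $\bar U$ shows that $U = 0$. The existence theorem quoted above therefore has a converse.

\begin{corollary}
Let $N \in \{2,3\}$, $W \notin \mathcal{N}$, $\epsilon \neq 0$, and let $\lambda$ be regular. The problem (\ref{stationary}) has a non-zero solution in $H^1(\R^N)$ if and only if $\lambda$ lies in a gap of $\spec(L)$, and this gap is bounded in the case $\sigma > 0$.
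\end{corollary}

Envelope approximations of (\ref{GP}) also suggest solitons which travel through the lattice or oscillate in shape. We treat both kinds together.

\begin{definition}
\label{def-recurrent} A continuous distributional solution $E \not\equiv 0$ of (\ref{GP}) is a {\em recurrent soliton} if there exist $T > 0$, $\ell \in 2\pi\Z^N$, $\lambda \in \R$ and $C,\alpha > 0$ such that
$$
E(x+\ell,t+T) = e^{-i\lambda T} E(x,t) \;\; \mbox{on } \R^{N+1}, \qquad |E(x,t)| \leq C e^{-\alpha |x|} \;\; \mbox{for } 0 \leq t \leq T .
$$
\end{definition}

For $\ell \neq 0$ this is a moving soliton with mean velocity $\ell/T$. For $\ell = 0$ it is a standing wave or a pulsating soliton.

\begin{theorem}
\label{theorem-moving} Let Assumption \ref{assumption} hold with $N \in \{2,3\}$. For all $W$ outside a negligible set and all $\epsilon \neq 0$, every recurrent soliton of (\ref{GP}) is a standing gap soliton, that is, $E = U(x) e^{-i\mu t}$ with $\mu \in \R \setminus \spec(L)$.
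\end{theorem}

The existence theory of \cite{PS} has been extended to gaps of two-dimensional potentials of finite size \cite{DPS09,DU} and to gaps opened at Dirac points \cite{BDDT}. Much less is known in the bands. A solution there is an embedded eigenfunction of $L + \sigma|U|^2$. Kuchment and Vainberg \cite{KV} excluded embedded eigenvalues for $N \leq 3$ and perturbations of size $O(e^{-|x|^r})$, $r > 4/3$, under a hypothesis on the irreducible components of the Fermi variety. Irreducibility of the Bloch variety was recently proved by Liu \cite{Liu}. This approach needs a Bloch transform which is entire in the quasi-momentum, and the decay of a soliton is too slow for that. We use no irreducibility. Embedded solitons do occur in other models \cite{CMYK}, including two-dimensional ones \cite{Yang}.

Moving pulses with small oscillatory tails were constructed for $N = 1$ on long finite intervals in \cite{PS08}, and in \cite{DPS24} for a wave equation. These works bound the tails from above. The non-persistence theorems of Sigal \cite{Sigal} and Denzler \cite{Denzler} concern perturbations of given solutions, and the non-existence theorem of \cite{GGSZ} concerns small Klein--Gordon breathers. In Theorems \ref{theorem-standing} and \ref{theorem-moving}, nothing is known in advance about the solution.

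The proof starts from a solvability condition. If a soliton $u$ survives a change $q$ of the potential, then $\int q \re(\bar u\psi) = 0$ for every slowly growing solution $\psi$ of the linearized equation. There are infinitely many such $\psi$. However, $q$ is periodic, so only the sum of $\re(\bar u \psi)$ over all cells enters, and this sum might vanish. The main point is to exclude such a cancellation. We differentiate it along rapidly oscillating changes of the potential and find that it passes to $|u|^{2j}\re(\bar u\psi)$ for every $j$. The powers of $|u|$ then separate the cells.

Transversality arguments for elliptic equations go back to Uhlenbeck \cite{Uhlenbeck}. Infinite codimension and rapidly oscillating test functions were used in this context by Henry \cite{Henry}. The generation of new directions by fast oscillations and a nonlinearity is an idea from control theory \cite{AS}. The linear estimates use the complex quasi-momenta of Thomas \cite{Thomas}, and Lemma \ref{lemma-algebraic} is in the spirit of the division and bootstrap argument of Agmon \cite{Agmon}.

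The paper is organized in the following way. Section 2 inverts the linear periodic operator in weighted spaces. Section 3 develops Lyapunov--Schmidt reductions for an arbitrary set of solutions. Section 4 derives the identities just described. Theorems \ref{theorem-standing} and \ref{theorem-moving} are proved in Sections 5 and 6.

\section{The linear periodic operator in weighted spaces}

After the substitution $E(x,t) = e^{-i\lambda t} u(x,t/T)$, both problems take the form
\begin{equation}
\label{main-eq} P u = \sigma |u|^2 u, \qquad P = i\beta\partial_t + \Delta + Q(x), \qquad Q = \lambda + \epsilon W, \quad \beta = 1/T .
\end{equation}
We work in three settings. Each has a domain $\Omega$, weights $\varrho_a$ for $0 \leq a < \alpha$, and a map $a \mapsto a^+ \in (a,\alpha)$ which measures a loss of weight.
\begin{itemize}
\item[(A)] $\Omega = \R^N$, $\alpha = \infty$, $\varrho_a = \langle x\rangle^a$, and $a^+ = a + N + 1$. Only regular $\lambda$ are admitted.
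\item[(B)] $\Omega = \R^N$, $\alpha < \infty$, $\varrho_a = \sum_{j} \cosh(a y_j)$ with $y = x$, and $a^+ = (a+\alpha)/2$.
\item[(C)] $N \leq 3$ and $\Omega = \R^{N+1}/\Z(\ell,1)$ with a fixed $\ell \in 2\pi\Z^N$. The rest is as in (B), with $y = x - \ell t$.
\end{itemize}
In (A) and (B) there is no variable $t$, and we put $\beta = 1$, $\ell = 0$. The derivative $\partial_t$ is always taken at fixed $x$. Let $\varrho_{-a} = 1/\varrho_a$ for $a > 0$, and define the spaces $H^s_a$ and $Y^s_a$ by the norms
$$
\|v\|_{s,a} = \|\varrho_a v\|_{H^s(\Omega)}, \qquad \|v\|_{Y^s_a} = \|(1-\partial_t^2)^{s/2}(\varrho_a v)\|_{L^2(\Omega)} .
$$
We write $L^2_a = H^0_a$, $\|v\|_a = \|v\|_{0,a}$, $H^{\infty}_a = \bigcap_s H^s_a$, and $X = \bigcap_{0 \leq a<\alpha} H^{\infty}_a$. The space $X$ is a separable Fr\'echet space. The embedding $H^s_b \subset L^2_a$ is compact for $s > 0$ and $b > a$. {\em All constants in the linear estimates are locally uniform in $(Q,\beta) \in \cW \times (0,\infty)$.}

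We first estimate a decaying function $v$ by $Pv$, in setting (A) (Lemma \ref{lemma-algebraic}) and in settings (B) and (C) (Lemma \ref{lemma-exponential}). Duality then gives a right inverse of $P$ on growing functions (Proposition \ref{prop-inverse}). The same estimates show that the solutions of interest belong to $X$ (Lemma \ref{lemma-smooth}).

\begin{lemma}
\label{lemma-algebraic} In setting (A), let $v \in L^2$ and $f = Pv$. For $j \in 2\pi\Z^N$, let $v_j, f_j \in L^2([0,2\pi]^N)$ be the restrictions of $v(\cdot + j)$, $f(\cdot+j)$. If $\sum_j \|f_j\| < \infty$, then for every $n$
\begin{equation}
\label{cell-bound} \|v_j\| \leq C \sum_{|j'| \geq c|j|} \|f_{j'}\| + C_n \langle j\rangle^{-n} \sum_{j'} \|f_{j'}\| ,
\end{equation}
where $c, C, C_n > 0$ do not depend on $v$.
\end{lemma}

\begin{proof}
Let $A(k) = (\nabla + ik)^2 + Q$ and $G(k) = e^{ik\cdot x} A(k)^{-1} e^{-ik\cdot x}$. Fix $k_0 \in \R^N$, let $d = \dim\ker A(k_0)$, and take $e$ from Definition \ref{def-regular} (any unit vector if $d = 0$). For $k$ near $k_0$, elimination of $(\ker A(k_0))^{\perp}$ reduces $A(k)$ to a holomorphic $d \times d$ matrix $M(k)$. This matrix is Hermitian for real $k$, $M(k_0) = 0$, and $e\cdot\nabla M(k_0)$ is definite. Since $\im M(k+i\eta) = \eta\cdot\nabla M(k) + O(|\eta|^2)$, there is a narrow open convex cone $\Gamma \ni e$ such that
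\begin{equation}
\label{cone-bound} \|G(k+i\eta)\| \leq C/|\eta| \quad \mbox{for real $k$ near $k_0$ and small } \eta \in \pm\Gamma .
\end{equation}
By Rouch\'e's theorem, $\zeta \mapsto \det M(k+\zeta e)$ has exactly $d$ zeros in a fixed small disc for real $k$ near $k_0$. They are real by (\ref{cone-bound}). The bound (\ref{cone-bound}) and the count of zeros persist under small changes of $Q$.

For a smooth function $\chi$ supported near $k_0$ and small $s > 0$, let
$$
G^{\pm}_s(j) = \int \chi(k) e^{ik\cdot j} G(k \pm ise)\,dk .
$$
We claim that, for some $c_1 \in (0,1)$ and uniformly in $s$,
\begin{equation}
\label{kernel} \|G^{\pm}_s(j)\| \leq C \;\; \mbox{for all } j, \qquad \|G^{\pm}_s(j)\| \leq C_n\langle j\rangle^{-n} \;\; \mbox{if } \pm e\cdot j \geq -c_1|j| .
\end{equation}
By (\ref{cone-bound}), the poles of $\zeta \mapsto G(k+\zeta e)$ are simple and have bounded residues. There are at most $d$ of them. After they are subtracted, the remainder is holomorphic and $O(1/|\im\zeta|)$, hence bounded in a smaller disc. The Fourier transform of $(\zeta - \zeta_0 \pm is)^{-1}$ on the real line is bounded uniformly in real $\zeta_0$ and $s > 0$, and remains so after a smooth cut-off. Integration along lines parallel to $e$ now gives the first bound. For the second bound, the vector $\eta = \pm e + 2c_1 j/|j|$ belongs to $\pm\Gamma$ if $c_1$ is small, and $\eta\cdot j \geq c_1|j|$. Extend $\chi$ to the points $k + i\tau\eta$, $0 \leq \tau \leq \tau_0$, by its Taylor polynomial of degree $n$ in $\tau$. Stokes' formula and (\ref{cone-bound}) bound the integral by
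$$
C_n e^{-c_1\tau_0|j|} + C_n \int_0^{\tau_0} \tau^{n-1} e^{-c_1\tau|j|} d\tau ,
$$
which proves (\ref{kernel}).

Let $\tilde v(k) = \sum_j e^{-ik\cdot j} v_j$, and define $\tilde f$ in the same way. Then $A(k) e^{-ik\cdot x}\tilde v = e^{-ik\cdot x}\tilde f$. The operator $A(k \pm ise) - A(k)$ is of the first order with coefficients $O(s)$. Hence (\ref{cone-bound}) and ellipticity give $\|G(k\pm ise)\tilde f(k)\| \leq C(\|\tilde v(k)\| + \|\tilde f(k)\|)$. Since $A(k)$ is invertible for almost all $k$, dominated convergence yields, for either sign,
$$
\int \chi(k) e^{ik\cdot j}\tilde v(k)\,dk = \lim_{s\to 0}\sum_{j'} G^{\pm}_s(j-j') f_{j'} .
$$
Choose the sign for which $\pm e\cdot j \geq 0$. If $|j'| < c_1|j|/2$, then $|j-j'| \geq |j|/2$ and the second bound in (\ref{kernel}) applies to $j - j'$. We use the first bound for the other $j'$. A finite partition of unity on $\R^N/\Z^N$ gives (\ref{cell-bound}).
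\end{proof}

\begin{lemma}
\label{lemma-exponential} In settings (B) and (C), let $0 \leq a < b$. If $v$ and $f = Pv$ belong to $L^2_b$, then
\begin{equation}
\label{basic} \|v\|_{Y^{1/8}_a} \leq C\|f\|_b .
\end{equation}
\end{lemma}

\begin{proof}
For $m \in \Z$, define $\hat v_m(k) \in l^2(\Z^N)$ by
$$
\hat v_m(k)_n = \int_{\Omega} v\, e^{-ik\cdot y - in\cdot x + 2\pi imt} .
$$
In setting (B) only $m = 0$ occurs. These functions are holomorphic for $|\im k|_1 < b$, where $|\cdot|_1$ is the $l^1$ norm. They satisfy $A_m(k)\hat v_m(k) = \hat f_m(k)$, where
$$
A_m(k) = {\rm diag}(p_n(k)) + \hat Q, \qquad p_n(k) = \beta(k\cdot\ell + 2\pi m) - (k+n)\cdot(k+n),
$$
and $\hat Q$ is a convolution operator of norm $\|Q\|_{\infty}$. Plancherel's theorem and a shift of indices give
\begin{gather}
\label{plancherel} \|(1-\partial_t^2)^{s/2}(e^{\eta\cdot y}v)\|^2_{L^2} \asymp \sum_m \langle m\rangle^{2s}\int_{[0,1]^N}\|\hat v_m(\kappa+i\eta)\|^2 d\kappa, \\
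\label{shift} \|\hat v_m(k+n)\| = \|\hat v_{m + n\cdot\ell/2\pi}(k)\|, \qquad n \in \Z^N .
\end{gather}
Fix $a < a_1 < b_1 < b$. By the mean value inequality, $\hat v_m$ is bounded in the tube $|\im k|_1 \leq b_1$, and
$$
\sum_m \mu_m^2 \leq C\|f\|_b^2, \qquad \mu_m := \sup\{\|\hat f_m(k)\| : |\re k|_{\infty} \leq 2, \; |\im k|_1 \leq b_1\} .
$$

{\em Step 1: a bound with a large loss.} Let $k = (k_1,k')$ with $k' \in [0,1]^{N-1}$, and put $M = \|Q\|_{\infty} + 1$. Let $k_1$ vary in the rectangle $D = \{|\re k_1| < 2, \; a_1/2 < \im k_1 < b + M + 1\}$. We have
\begin{equation}
\label{imaginary} \im p_n = (\beta\ell_1 - 2\re k_1 - 2n_1)\im k_1 .
\end{equation}
Let $Z$ be the set of $n$ with $\inf_D|p_n| < M$, and let $\Pi_Z$ be the corresponding coordinate projection. For $n \in Z$, (\ref{imaginary}) gives $|n_1| \leq C$. It follows that $\sup_D|p_n| \leq C$ and $|2\pi\beta m - |k'+n'|^2| \leq C$. Since $m = 0$ or $N - 1 \leq 2$, we obtain $|Z| \leq C\langle m\rangle^{1/2}$.

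For a large constant $M_1$, all entries of the diagonal part of $\tilde A = A_m + M_1\Pi_Z$, that is, of $\tilde A - \hat Q$, have modulus at least $M$. Hence $\|\tilde A^{-1}\| \leq 1$ on $D$. The matrix $J = I - M_1\Pi_Z\tilde A^{-1}\Pi_Z$ of size $|Z|$ is holomorphic on $D$ and has norm at most $1 + M_1$. We have $\hat v_m = \tilde A^{-1}(\hat f_m + M_1\Pi_Z\hat v_m)$, and so $J\Pi_Z\hat v_m = \Pi_Z\tilde A^{-1}\hat f_m$. Therefore
$$
|\det J|\,\|\hat v_m\| \leq C^{|Z|+1}\|\hat f_m\| \qquad \mbox{for } k_1 \in D, \;\; \im k_1 < b .
$$
Choose $k_1^*$ with $\im k_1^* = b + M$ and $\re k_1^* \in [0,1]$, so that $\beta\ell_1 - 2\re k_1^*$ is an odd integer. At this point $\|A_m^{-1}\| \leq 1$ by (\ref{imaginary}), and $J^{-1} = I + M_1\Pi_Z A_m^{-1}\Pi_Z$. Thus the subharmonic function $(|Z|+1)^{-1}\log|\det J|$ is at most $C$ on $D$ and at least $-C$ at $k_1^*$. Such functions form a bounded set in $L^1_{\rm loc}(D)$ \cite[Theorem 4.1.9]{Hormander}. The mean value inequality for $\log\|\hat v_m\|$ on a small disc in the $k_1$-plane now gives
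$$
\|\hat v_m(k)\| \leq e^{C\langle m\rangle^{1/2}}\|f\|_b \qquad \mbox{for } \re k \in [0,1]^N, \;\; \im k = (a_1,0,\dots,0) .
$$
The same holds at every vertex of the polytope $|\im k|_1 \leq a_1$. By (\ref{shift}), it holds for all $\re k$ if $\langle m\rangle$ is replaced by $\langle m\rangle + |\re k|$. Apply the three lines theorem to $h(k) = e^{-k\cdot k}\hat v_m(k)$. It shows that $\log\sup_{\kappa \in \R^N}\|h(\kappa+i\eta)\|$ is convex in $\eta$, so its maximum on the polytope is attained at a vertex. Hence
\begin{equation}
\label{rough} \|\hat v_m(k)\| \leq e^{C\langle m\rangle^{1/2}}\|f\|_b \qquad \mbox{for } |\re k|_{\infty} \leq 2, \;\; |\im k|_1 \leq a_1 .
\end{equation}
In setting (B), this and (\ref{plancherel}) finish the proof.

{\em Step 2: removal of the loss for large $|m|$.} Let $\Lambda = |m|^{3/4}$. Let $\|\cdot\|_{\Lambda}$ be the $L^2$ norm on $\mathbb{C}^N$ for the probability measure proportional to $e^{-\Lambda|\zeta|^2}$. For $g \in C_0^{\infty}(\mathbb{C}^N)$ and $\partial = \partial/\partial\zeta_1$, we have the standard identity $\|(\partial - \Lambda\bar\zeta_1)g\|_{\Lambda}^2 = \|\bar\partial g\|_{\Lambda}^2 + \Lambda\|g\|_{\Lambda}^2$. Writing $1 = \partial(\zeta_1 - \zeta_*)$ with any $\zeta_* \in \mathbb{C}$ and integrating by parts, we find
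$$
\|g\|_{\Lambda}^2 \leq \|(\zeta_1-\zeta_*)g\|_{\Lambda}\left(\Lambda^{1/2}\|g\|_{\Lambda} + 2\|\bar\partial g\|_{\Lambda}\right),
$$
and consequently
\begin{equation}
\label{fock} \|g\|_{\Lambda} \leq 3\Lambda^{1/2}\|(\zeta_1-\zeta_*)g\|_{\Lambda} + \|\bar\partial g\|_{\Lambda} .
\end{equation}

Fix $k$ with $\re k \in [0,1]^N$ and $|\im k|_1 \leq a$. Let $\chi(\zeta)$ be a cut-off function, equal to one near zero, with support so small that (\ref{rough}) applies at $k+\zeta$. Put $V(\zeta) = \hat v_m(k+\zeta)$. The function $\tilde p_n(\zeta) = p_n(k+\zeta) + \zeta\cdot\zeta$ is affine, with gradient $\beta\ell - 2(k+n)$. If $|n|^2 \leq \pi\beta|m|$, then $|\tilde p_n| \geq c|m|$ on the support of $\chi$. Otherwise the gradient has length at least $c|m|^{1/2}$, and we use (\ref{fock}) after a unitary rotation. In both cases,
$$
\|\chi V_n\|_{\Lambda} \leq C|m|^{-1/8}\|\chi\tilde p_nV_n\|_{\Lambda} + \||\nabla\chi|V_n\|_{\Lambda} .
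$$
We sum the squares over $n$. The operator ${\rm diag}(\tilde p_n) - A_m$ is bounded uniformly in $m$, so its contribution is absorbed by the left side. Moreover, $\|V(0)\| \leq C\|\chi V\|_{\Lambda}$ by the mean value inequality. Using (\ref{rough}) on the support of $\nabla\chi$, we arrive at
$$
\|\hat v_m(k)\| \leq C|m|^{-1/8}\mu_m + e^{C|m|^{1/2} - c|m|^{3/4}}\|f\|_b .
$$
Together with (\ref{rough}) for bounded $m$ and with (\ref{plancherel}), this proves (\ref{basic}).
\end{proof}

\begin{proposition}
\label{prop-inverse} In each setting, let $0 \leq a < \alpha$ and $b = a^+$.
\begin{itemize}
\item[(i)] If $v \in L^2_b$ and $Pv \in H^s_b$ with $s \geq 0$, then $v \in H^{s+1/8}_a$.
\item[(ii)] There is a complex-linear operator $R_a$ on $L^2_{-a}$ such that $PR_a = I$ and $\|R_af\|_{s+1/8,-b} \leq C_s\|f\|_{s,-a}$ for all $s \geq 0$.
\end{itemize}
\end{proposition}

\begin{proof}
The estimate (\ref{basic}) holds in setting (A) as well. Indeed, (\ref{cell-bound}) gives $\langle j\rangle^{n}\|v_j\| \leq C\sum_{j'}\langle j'\rangle^{n}\|f_{j'}\|$ with $n = a + (N+1)/2$, and we apply the Cauchy--Schwarz inequality. Thus, in all settings, the map $Pv \mapsto v$ extends to a bounded operator $G_0 : L^2_b \to Y^{1/8}_a$, which we take to be zero on the orthogonal complement of its original domain.

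In (A) and (B), put $G = G_0$. In (C), let $\tau_r$ be the translation by $r$ in $t$, which commutes with $P$, and put
$$
G = \int\gamma(r)\,\tau_rG_0\tau_{-r}\,dr, \qquad \gamma \in C_0^{\infty}(\R), \quad \int\gamma = 1 .
$$
Then $GPv = v$ whenever $v, Pv \in L^2_b$. A commutator with $\partial_t$ only replaces $\gamma$ by $-\gamma'$. Hence $G : Y^n_b \to Y^{n+1/8}_a$ is bounded for integers $n \geq 0$. For the same reason, the $L^2(\Omega)$-adjoint $R_a = G^*$ is bounded from $Y^{n-1/8}_{-a}$ to $Y^n_{-b}$. By interpolation, both operators gain $1/8$ in the scale $Y^s$ for all $s \geq 0$. Duality gives $PR_a = I$.

It remains to use, for a weight index $c$ of either sign, the regularity estimate
$$
\|v\|_{s,c} \leq C\left(\|v\|_{Y^s_c} + \|Pv\|_{s-1,c}\right), \qquad s \geq 0 .
$$
To prove it, suppose that $\varrho_cv \in H^{s'}$ with $0 \leq s' \leq s$. Then $\Delta(\varrho_cv) \in H^{s'-1}$. The part of $\varrho_c v$ whose spatial frequency exceeds its temporal frequency is therefore in $H^{s'+1}$. The other part is in $H^s$, because $v \in Y^s_c$. Finitely many steps from $s' = 0$ give the estimate.
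\end{proof}

\begin{lemma}
\label{lemma-smooth} The solutions in Theorem \ref{theorem-standing}(i), Theorem \ref{theorem-standing}(ii) and Definition \ref{def-recurrent} give solutions $u \in X$ of (\ref{main-eq}) in settings (A), (B) and (C), respectively. In the last two settings, $1/\alpha$ can be taken to be an integer.
\end{lemma}

\begin{proof}
We first show that $\varrho_au \in L^2\cap L^{\infty}$ for all $a < \alpha$. In (B) and (C) this is clear, and $\alpha$ may be decreased. In (A), the interior elliptic estimate bounds $\|u_j\|_{\infty}$ by the $L^2$ norm of $u$ on the cell and its neighbors. Hence $\sum_j\|u_j\|_{\infty}^2 < \infty$. By Lemma \ref{lemma-algebraic}, the function $m(r) = \sup_{|j|\geq r}\|u_j\|$ satisfies $m(r) \leq o(1)\,m(cr) + C_nr^{-n}$ as $r \to \infty$, with $c < 1$. For large $r$ we get $r^nm(r) \leq \frac12(cr)^nm(cr) + C_n$. Thus $r^nm(r)$ is bounded for every $n$, as required.

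The space $H^s\cap L^{\infty}$ is an algebra. If $u \in H^s_a$ for all $a < \alpha$, the same is therefore true of $Pu = \sigma|u|^2u$. Proposition \ref{prop-inverse}(i) then raises $s$ by $1/8$.
\end{proof}

\section{Lyapunov--Schmidt reductions for sets of solutions}

Fix one of the three settings. By a {\em solution} we now mean a point $z = (W,\epsilon,\lambda,\beta,u)$ with $\epsilon \neq 0$ and $u \in X$ which satisfies (\ref{main-eq}). Solutions form a separable metrizable space. We call a set of solutions negligible if the set of its potentials $W$ is negligible. The linearized operator
$$
\cL_z = P - B_u, \qquad B_uv = \sigma\left(|u|^2v + 2u\re(\bar uv)\right),
$$
is real-linear and symmetric for the product $\langle f,g\rangle = \re\int_{\Omega}\bar fg$. The operator $B_u$ maps $H^s_{-a}$ to $H^s_a$ for all $0 \leq a < \alpha$.

Let $S$ be a set of solutions which is {\em not} negligible. Remove from $S$ all its relatively open negligible subsets, and call the remainder $S^*$. The removed set is negligible by the Lindel\"of property. Hence $S^* \neq \emptyset$, and {\em no non-empty relatively open subset of $S^*$ is negligible}.

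The set $S^*$ need not be a manifold, but we shall be able to differentiate along it. Locally, $u$ is controlled by $W$ and finitely many parameters (Lemma \ref{lemma-LS}). As a result, $S^*$ has many tangent vectors (Lemma \ref{lemma-tangent}). Solutions of the linearized equation can be carried along these vectors (Lemma \ref{lemma-transport}).

\begin{lemma}
\label{lemma-LS} Every solution has an open neighborhood $O$ and a finite-dimensional real space $\Phi \subset C_0^{\infty}(\Omega)$, with orthogonal projection $\Pi$, such that the following holds. For $z \in O$ and $0 \leq a < \alpha$ there is a real-linear operator $\cR_{z,a}$ with $\cL_z\cR_{z,a}g - g \in \Phi$ and
\begin{equation}
\label{right-inverse} \|\cL_z\cR_{z,a}g - g\|_0 \leq C\|g\|_{-a}, \qquad \|\cR_{z,a}g\|_{s+1/8,-a^+} \leq C_s\|g\|_{s,-a}, \quad s \geq 0 .
\end{equation}
Moreover,
\begin{equation}
\label{apriori} \|v\|_a \leq C\left(\|\cL_zv\|_{a^+} + \|\Pi v\|_0\right), \qquad v \in X .
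\end{equation}
The constants are locally uniform in $z$.
\end{lemma}

\begin{proof}
For $z$ in a small neighborhood $O$, the operators $K_z = B_uR_0$ map the unit ball of $L^2$ into a fixed ball of $H^{1/8}_{0^+}$. That ball is precompact in $L^2$. We can therefore choose $\Phi$ such that $\|(I-\Pi)K_z\| \leq 1/2$ on $L^2$ for all $z \in O$. Put
$$
\cR_{z,a}g = R_ag + R_0f, \qquad \mbox{where } f = B_uR_ag + (I-\Pi)K_zf .
$$
Then $\cL_z\cR_{z,a}g = g - \Pi K_zf$. Since $K_z$ gains $1/8$ of a derivative, the equation for $f$ gives $\|f\|_{s,0} \leq C_s\|g\|_{s,-a}$, and (\ref{right-inverse}) follows. The identity $\langle v,g\rangle = \langle\cL_zv,\cR_{z,a}g\rangle + \langle\Pi v,K_zf\rangle$ implies (\ref{apriori}).
\end{proof}

From now on, $O$ and $\Phi$ are associated with some point of $S^*$, and $r = \dim\Phi + 4$.

\begin{lemma}
\label{lemma-tangent} Let $z \in S^*\cap O$, and let $\cF$ be a Fourier subspace of dimension $r$. There exist $q \in \cF\setminus\{0\}$, numbers $\delta_n > 0$, and sequences $z_n, z_n' \to z$ in $S^*$ such that
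\begin{equation}
\label{secant} \frac{Q_n'-Q_n}{\delta_n} \to q \;\; \mbox{uniformly}, \qquad \frac{\beta_n'-\beta_n}{\delta_n} \to 0, \qquad \frac{\Pi(u_n'-u_n)}{\delta_n} \to 0 .
\end{equation}
For $0 \leq a < \alpha$, the quotients $v_n = (u_n'-u_n)/\delta_n$ satisfy $\limsup\|v_n\|_a \leq C\|q\|_{\infty}$, where $C$ does not depend on $\cF$. Every weak limit $\dot u$ of $v_n$ satisfies $\cL_z\dot u = -qu$ and $\Pi\dot u = 0$.
\end{lemma}

\begin{proof}
Let $p = (\epsilon,\lambda,\beta,\Pi u) \in \R^{r-1}$, and let $\pi_{\cF}$ be the Fourier projection onto $\cF$. Suppose that
\begin{equation}
\label{lipschitz} \|\pi_{\cF}(W'-W'')\|_{\infty} \leq C\left(\|(I-\pi_{\cF})(W'-W'')\|_{\infty} + |p'-p''|\right)
\end{equation}
for all $z', z''$ in a neighborhood of $z$ in $S^*$, on which we may assume $p$ to be bounded. The inequality persists on the closure of the set of the corresponding pairs $(W',p')$. The projection of this closure to $\cW$ is closed, because $p'$ is bounded. It meets each translate of $\cF$ in a Lipschitz image of a subset of $\R^{r-1}$, so it is thin. This contradicts the defining property of $S^*$.

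Hence (\ref{lipschitz}) fails with $C = n$ for some pairs $z_n, z_n' \to z$. Put $\delta_n = \|\pi_{\cF}(W_n'-W_n)\|_{\infty}$. Then $|p_n'-p_n| = o(\delta_n)$, and a subsequence of $(W_n'-W_n)/\delta_n$ converges uniformly to a non-zero element of $\cF$. Since $\epsilon \neq 0$, this gives (\ref{secant}). Subtraction of the two equations yields
$$
\cL_{z_n}v_n = -\delta_n^{-1}(P_n'-P_n)u_n' + O\left(|u_n'-u_n|\,(|u_n|+|u_n'|)\,|v_n|\right).
$$
The first term tends to $-qu$ in $L^2_{a^+}$. The second has norm $o(1)\|v_n\|_a$ in that space. The remaining assertions follow from (\ref{apriori}).
\end{proof}

For $z \in O$, let $\cK(z)$ be the real space of all $\psi \in \bigcup_{0 \leq a<\alpha}H^{\infty}_{-a}$ with $\cL_z\psi \in \Phi$. Define the periodization $\rho_z\psi \in L^1(\T^N)$ by
$$
\int_{\T^N}g\,\rho_z\psi = \int_{\Omega}g\re(\bar u\psi), \qquad g \in \cW .
$$
Put
$$
\Theta_z\psi = (\cL_z\psi,\rho_z\psi) \in \Phi\times L^1(\T^N), \qquad \cK_0(z) = \{\psi \in \cK(z) : \Theta_z\psi = 0\} .
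$$
We measure distances by $d_a(z,z') = \|Q'-Q\|_{\infty} + |\beta'-\beta| + \|u'-u\|_a$.

\begin{lemma}
\label{lemma-transport} The map $\Theta_z$ has finite rank on $\cK(z)$ for $z \in S^*\cap O$. There is a non-empty relatively open set $O_1 \subset S^*\cap O$ with the following property. For $z \in O_1$ and $\psi \in \cK_0(z)$ there exist $b < \alpha$ and $C$ such that any sequences $z_n, z_n' \to z$ in $S^*$ admit, for large $n$, functions $\psi_n \in \cK_0(z_n)$ and $\psi_n' \in \cK_0(z_n')$ with
$$
\psi_n,\psi_n' \to \psi \;\; \mbox{in } H^{\infty}_{-b}, \qquad \|\psi_n'-\psi_n\|_{-b} \leq C\,d_b(z_n,z_n') .
$$
\end{lemma}

\begin{proof}
Let $q$ be given by Lemma \ref{lemma-tangent}. For $\psi \in \cK(z)\cap H^{\infty}_{-a}$ and a weak limit $\dot u \in L^2_a$,
$$
\int_{\T^N}q\,\rho_z\psi = -\langle\cL_z\dot u,\psi\rangle = -\langle\dot u,\cL_z\psi\rangle = 0,
$$
because $\Pi\dot u = 0$. Thus every Fourier subspace of dimension $r$ contains a non-zero function orthogonal to $\rho_z\cK(z)$. Any $r$ independent functions have a non-zero $r\times r$ minor of Fourier coefficients. Therefore $\dim\rho_z\cK(z) < r$, and the rank of $\Theta_z$ is less than $r + \dim\Phi$.

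For $z', z'' \in O$ and $\phi \in \cK(z')\cap H^{\infty}_{-a}$, put
$$
\mathcal{C}_{z',z''}\phi = \phi - \cR_{z'',a}(\cL_{z''}-\cL_{z'})\phi \in \cK(z'') .
$$
Let $z', z'' \to z$, and let $\phi$ stay in a bounded set of $H^{\infty}_{-a}$. Then $(\cL_{z''}-\cL_{z'})\phi$ tends to zero in $H^{\infty}_{-a}$, and its norm in $L^2_{-a}$ is at most $Cd_a(z',z'')$. By (\ref{right-inverse}), $\mathcal{C}_{z',z''}\phi - \phi \to 0$ in $H^{\infty}_{-a^+}$, and
\begin{equation}
\label{transport} \|\mathcal{C}_{z',z''}\phi - \phi\|_{-a^+} + \|\Theta_{z''}\mathcal{C}_{z',z''}\phi - \Theta_{z'}\phi\| \leq C\,d_a(z',z'') .
\end{equation}
Here $C$ depends on $\phi$ only through one of the norms $\|\phi\|_{s,-a}$. In particular, the rank of $\Theta_z$ is lower semicontinuous. Let $O_1$ be the subset of $S^*\cap O$ where it is maximal.

Let $z \in O_1$ and $\psi \in \cK_0(z)$. Choose $\phi^i \in \cK(z)$ whose images form a basis of the range of $\Theta_z$, and choose $a$ with $\psi,\phi^i \in H^{\infty}_{-a}$. For $z'' \in S^*$ near $z$, the vectors $\Theta_{z''}\mathcal{C}_{z,z''}\phi^i$ are close to $\Theta_z\phi^i$. By maximality they form a basis of the range of $\Theta_{z''}$. For $\phi \in \cK_0(z')$ there are therefore unique coefficients $c_i$ such that
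$$
\mathcal{C}_{z',z''}\phi - \sum_ic_i\,\mathcal{C}_{z,z''}\phi^i \in \cK_0(z''),
$$
and $|c_i| \leq Cd_a(z',z'')$ by (\ref{transport}). We apply this construction to $\psi$ with $(z',z'') = (z,z_n)$ and obtain $\psi_n$. We apply it again to $\psi_n$, with $(z',z'') = (z_n,z_n')$ and with $a^+$ in place of $a$, and obtain $\psi_n'$. The assertion holds with $b = (a^+)^+$.
\end{proof}

\section{Rapidly oscillating variations of the potential}

We now choose the Fourier subspace in Lemma \ref{lemma-tangent} to be
$$
\cF_{\kappa} = {\rm Span}\{\cos(j\kappa\,n\cdot x) : 1 \leq j \leq r\},
$$
where $n \in \Z^N\setminus\{0\}$ is fixed and the integer $\kappa$ tends to infinity. Let $q_{\kappa} \in \cF_{\kappa}$ be the resulting variation. After rescaling $\delta_n$ and, if necessary, exchanging the two sequences, we may assume that all coefficients of $q_{\kappa}$ lie in $[-1,1]$ and that one of them equals $1$.

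The response to $q_{\kappa}$ is local at high frequency (Lemma \ref{lemma-oscillation}). This turns one identity on $S^*$ into infinitely many (Proposition \ref{prop-identities}). We regard pairs of complex functions as $\R^4$-valued functions. We write $e = n/|n|$, $\partial_e = e\cdot\nabla$, $\partial_0 = \partial_t$ and $e_0 = 0$.

\begin{lemma}
\label{lemma-oscillation} Let $w \in H^{\infty}_b\times H^{\infty}_{-b}$ and $\mathcal{H} = H^{\infty}_{-b}\times H^{\infty}_b$. Let $\mathcal{M} = M_0\partial_t + M_1(x,t)$ have real matrix coefficients, and suppose that its transpose $\mathcal{M}^{\top}$ maps $\mathcal{H}$ to itself. Let $\dot w_{\kappa}$ be bounded in $L^2_b\times L^2_{-b}$ and satisfy
\begin{equation}
\label{variation} (\Delta + \mathcal{M})\dot w_{\kappa} = -q_{\kappa}w .
\end{equation}
Suppose that $h,h_0,\dots,h_N \in \mathcal{H}$ and that, for all positive integers $k$ and $\kappa$,
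\begin{equation}
\label{linear-identity} \int_{\Omega}\cos(k\,n\cdot x)\Big(h\cdot\dot w_{\kappa} + \sum_{l=0}^Nh_l\cdot\partial_l\dot w_{\kappa}\Big) = 0,
\end{equation}
with derivatives in the weak sense. Then
$$
\int_{\Omega}\Big(h\cdot w + \sum_{l=0}^Nh_l\cdot(\partial_lw - 2e_l\partial_ew)\Big) = 0 .
$$
\end{lemma}

\begin{proof}
Let $\cos(Ke\cdot x)$ be the mode of $q_{\kappa}$ with coefficient $1$, so that $K \asymp \kappa$. For $f \in \mathcal{H}$, put $I(f) = \int e^{-iKe\cdot x}f\cdot\dot w_{\kappa}$. All derivatives of $f\cdot w$ are integrable. Testing (\ref{variation}) with $e^{-iKe\cdot x}f$ therefore gives
$$
K^2I(f) = \frac12\int f\cdot w - 2iK\,I(\partial_ef) + I\big((\Delta+\mathcal{M}^{\top})f\big) + O(K^{-\infty}) .
$$
We know that $I(f) = O(1)$ for each $f$. Repeated substitution gives first $I(f) = O(K^{-1})$, then $I(f) = O(K^{-2})$, and finally
$$
I(f) = \frac{1}{2K^2}\int f\cdot w + \frac{i}{K^3}\int f\cdot\partial_ew + O(K^{-4}) .
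$$
By (\ref{linear-identity}), the real part of $I(h) + \sum_l\left(iKe_lI(h_l) - I(\partial_lh_l)\right)$ vanishes. We multiply it by $2K^2$ and let $\kappa \to \infty$.
\end{proof}

\begin{proposition}
\label{prop-identities} For all $z \in O_1$, $\psi \in \cK_0(z)$, $g \in \cW$ and integers $j \geq 0$,
\begin{equation}
\label{moments} \int_{\Omega}g(x)\,|u|^{2j}\re(\bar u\psi) = 0 .
\end{equation}
\end{proposition}

\begin{proof}
The pair $w = (u,\psi)$ solves the system
\begin{equation}
\label{system} \Delta w = -i\beta w_t - Qw + (\sigma|u|^2u,\,B_u\psi) .
\end{equation}
Consider real polynomials $F$ in $\beta$, $w$ and the first derivatives of $w$, in which every monomial has exactly one factor from $(\psi,\partial\psi)$ and at least one factor from $(u,\partial u)$. Let $\mathcal{I}$ be the linear space of those $F$ for which $\int_{\Omega}gF = 0$ for all $z \in O_1$, $\psi \in \cK_0(z)$ and $g \in \cW$. Define
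$$
\cD_eF = F_w\cdot w + \sum_{l=0}^NF_{\partial_lw}\cdot(\partial_lw - 2e_l\partial_ew) .
$$

We claim that $\cD_e\mathcal{I} \subset \mathcal{I}$. Fix $F \in \mathcal{I}$, $z$, $\psi$ and $g$. For each $\kappa$, Lemmas \ref{lemma-tangent} and \ref{lemma-transport} give two sequences of solutions of (\ref{system}), with parameters as in (\ref{secant}), which converge to $w$ in $X\times H^{\infty}_{-b}$. Their difference quotients have a weak limit $\dot w_{\kappa}$ in $L^2_b\times L^2_{-b}$ along a subsequence. Both $b$ and the bound on $\dot w_{\kappa}$ are independent of $\kappa$. The limit solves the linearization of (\ref{system}), which has the form (\ref{variation}). The coefficients of $\mathcal{M}$ are bounded together with all their derivatives, and the first equation does not contain $\dot\psi$. Hence $\mathcal{M}^{\top}$ preserves $\mathcal{H}$.

The identity $\int\cos(k\,n\cdot x)\,gF = 0$ holds along both sequences. We subtract, divide by $\delta_n$, and move the derivatives off the difference quotient. The coefficients converge in $\mathcal{H}$, and $\beta$ makes no contribution by (\ref{secant}). The limit is (\ref{linear-identity}) with $h = gF_w$ and $h_l = gF_{\partial_lw}$. Lemma \ref{lemma-oscillation} gives $\int g\,\cD_eF = 0$, as claimed.

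Let $F_j = |u|^{2j-2}\re(\bar u\psi)$, which is homogeneous of degree $2j$ in $w$. By the definition of $\cK_0(z)$, we have $F_1 \in \mathcal{I}$. Suppose that $F_j \in \mathcal{I}$. The system (\ref{system}) gives $(\Delta + 2jQ)F_j(w) = H_1 + H_2 + H_3$, where
\begin{gather*}
H_1 = F_j''[\partial_1w,\partial_1w], \qquad H_2 = \sum_{l=2}^NF_j''[\partial_lw,\partial_lw] - \beta F_j'[iw_t], \\
H_3 = F_j'[(\sigma|u|^2u,B_u\psi)] = (2j+2)\,\sigma F_{j+1} .
\end{gather*}
Since $\Delta g + 2jQg \in \cW$, the sum $H = H_1+H_2+H_3$ belongs to $\mathcal{I}$. Take $e = (1,0,\dots,0)$. Then $\cD_e$ counts each factor $\partial_1w$ with weight $-1$ and each of the factors $w$, $\partial_l w$, $l \neq 1$, with weight $+1$. Thus $H_1$, $H_2$, $H_3$ are eigenvectors of $\cD_e$ with the eigenvalues $2j-4$, $2j$, $2j+2$. It follows that
$$
12H_3 = (\cD_e - 2j + 4)(\cD_e - 2j)H \in \mathcal{I} .
$$
Since $\sigma \neq 0$, we conclude that $F_{j+1} \in \mathcal{I}$.
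\end{proof}

\section{Non-existence of solitons in the spectral bands}

We work here in setting (A) or (B). To draw a pointwise conclusion from (\ref{moments}), we show that $|u|$ generically distinguishes the cells of the lattice (Lemma \ref{lemma-distinct}). The conclusion will contradict the existence of infinitely many Bloch waves. We use the classical unique continuation theorem: a smooth function with $|\Delta v| \leq C|v|$ on $\R^N$ which vanishes on a ball is zero.

\begin{lemma}
\label{lemma-distinct} Let $S_1$ be the set of solutions with $u \neq 0$ such that $|u(x+j)| = |u(x)|$ on some ball for some $j \in 2\pi\Z^N\setminus\{0\}$. Then $S_1$ is negligible.
\end{lemma}

\begin{proof}
It suffices to consider the set $S$ defined by one vector $j$ and one ball $D$ with rational center and radius. Suppose that $S$ is not negligible. Put $\tilde u = u(\cdot+j)$ and $w = (u,\tilde u)$. Both components satisfy
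$$
\Delta|u|^2 = 2|\nabla u|^2 + 2(\sigma|u|^2 - Q)|u|^2 .
$$
Hence $F = |\nabla u|^2 - |\nabla\tilde u|^2$ vanishes on $D$ for every element of $S$. Take $z \in S^*\cap O$, and differentiate this identity along the sequences of Lemma \ref{lemma-tangent} for $\cF_{\kappa}$. We obtain (\ref{variation}) and (\ref{linear-identity}) with $\dot w_{\kappa} = (\dot u,\dot u(\cdot+j))$, a block-diagonal $\mathcal{M}$, $h = 0$, and $h_l = gF_{\partial_lw}$ for any real $g \in C_0^{\infty}(D)$. By Lemma \ref{lemma-oscillation},
$$
0 = \cD_eF = 2F - 4\left(|\partial_eu|^2 - |\partial_e\tilde u|^2\right) \quad \mbox{on } D .
$$
This holds for all rational directions $e$, and by continuity for all directions.

On a smaller ball, $u \neq 0$, and we write $u = |u|e^{i\theta}$, $\tilde u = |u|e^{i\tilde\theta}$. Then $(\partial_e\theta)^2 = (\partial_e\tilde\theta)^2$ for all $e$, so $\nabla\tilde\theta = \pm\nabla\theta$ at each point. One of the two signs holds on a ball. There $\tilde u$ equals $cu$ or $c\bar u$ with a constant $|c| = 1$. All these functions solve (\ref{main-eq}), so the equality extends to $\R^N$ by unique continuation. Thus $|u|$ has the period $j$, which is impossible for $0 \neq u \in L^2$.
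\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-standing}]
By Lemma \ref{lemma-smooth}, only countably many settings need to be considered. By Lemma \ref{lemma-distinct}, it suffices to show in each of them that
$$
S = \{z \notin S_1 : u \neq 0, \; \lambda \in \spec(L)\}
$$
is negligible. Suppose that it is not, and take $z \in O_1$.

For $\psi \in \cK_0(z)$, the identities (\ref{moments}) say that for every $x$ the compactly supported finite measure
$$
\sum_{j \in 2\pi\Z^N}\re(\bar u\psi)(x+j)\;\delta_{|u(x+j)|^2}
$$
has zero moments. This measure is therefore zero. Since $z \notin S_1$, Baire's theorem shows that the numbers $|u(x+j)|$ are pairwise distinct for a dense set of $x$. By continuity,
\begin{equation}
\label{pointwise} \re(\bar u\psi) \equiv 0 \qquad \mbox{for all } \psi \in \cK_0(z) .
\end{equation}

Let $b = (0^+)^+$, and let $\mathcal{V}$ be the kernel of $P$ in $H^{\infty}_{-b}$. We claim that this complex space has infinite dimension. Since $\lambda \in \spec(L)$, the operator $A(k) = (\nabla+ik)^2 + Q$ has a kernel at some real point $k_0$. Near $k_0$, it has a kernel precisely at the zeros of the holomorphic function $\det M(k)$, where $M$ is the reduced matrix from the proof of Lemma \ref{lemma-algebraic}. Since $N \geq 2$, the zero $k_0$ is not isolated. In setting (A), that proof even gives a real zero on every nearby real line parallel to $e$. In both settings we obtain infinitely many Bloch waves in $H^{\infty}_{-b}$ with distinct Floquet multipliers, and the claim follows.

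The operators
$$
\Gamma_1 = I - R_0B_u, \qquad \Gamma_2 = I - \sigma R_0|u|^2
$$
are compact perturbations of the identity on $L^2_{-b}$, and $\Gamma_2$ is complex-linear. If $\Gamma_1\psi \in \mathcal{V}$, then $\psi \in H^{\infty}_{-b}$ by Proposition \ref{prop-inverse}(ii), and $\cL_z\psi = P\Gamma_1\psi = 0$. Thus the preimage $\Gamma_1^{-1}\mathcal{V}$ lies in $\cK(z)$. By Lemma \ref{lemma-transport}, the subspace $\mathcal{U} = \cK_0(z)\cap\Gamma_1^{-1}\mathcal{V}$ has finite codimension in this preimage. Hence $\Gamma_1\mathcal{U}$ has finite real codimension in $\mathcal{V}$.

By (\ref{pointwise}), $\Gamma_1 = \Gamma_2$ on $\mathcal{U}$. Since $\ker\Gamma_2$ has finite dimension, $\mathcal{U}$ has finite real codimension in the infinite-dimensional complex space $\Gamma_2^{-1}\mathcal{V}$. Consequently, there is a function $\psi \neq 0$ such that both $\psi$ and $i\psi$ belong to $\mathcal{U}$. Then (\ref{pointwise}) gives $\bar u\psi \equiv 0$. By unique continuation, $u \neq 0$ on a dense set. Hence $\psi = 0$, a contradiction.
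\end{proof}

\begin{remark}
{\rm The proof does not decide whether a given potential belongs to $\mathcal{N}$, and it does not settle the conjecture of \cite{Pankov} for every potential. It also leaves open solutions with slower than exponential decay at the thresholds. At the edges of gaps, solutions which tend to zero at infinity can exist \cite{BD}.}
\end{remark}

\section{Non-existence of moving and pulsating solitons}

We now work in setting (C). A solution with time-independent modulus is a standing wave (Lemma \ref{lemma-modulus}). For any other solution, the identities (\ref{moments}) relate the values of $\psi$ at finitely many points of $\Omega$. Waves of high frequency cannot satisfy such a relation.

\begin{lemma}
\label{lemma-modulus} Let $0 \neq u \in X$ solve (\ref{main-eq}), and let $\partial_t|u|^2 \equiv 0$. Then $\ell = 0$ and $u = U(x)e^{-2\pi imt}$ for some $m \in \Z$.
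\end{lemma}

\begin{proof}
The function $A(x) = |u|$ decays and has the period $\ell$, so $\ell = 0$. On the set $\{A > 0\}$ we have $u(x,t) = e^{i\theta(x,t)}u(x,0)$, with the smooth real function $\theta = \int_0^t\im(u_t/u)\,dt$. By conservation of mass, the current $\im(\bar u\nabla u)$ is divergence-free. Subtracting its values at the times $t$ and $0$, we find
$$
\nabla\cdot(A^2\nabla\theta) = 0, \qquad A|\nabla\theta| \leq |\nabla u(\cdot,t)| + |\nabla u(\cdot,0)| .
$$
We test this equation with the compactly supported function $\chi(A/s)\arctan\theta$, where $\chi \geq 0$ is smooth, $\chi = 0$ on $[0,1]$ and $\chi = 1$ on $[2,\infty)$. The term with $\chi'$ is bounded by
$$
C\int_{s<A<2s}\left(|\nabla u(\cdot,t)|^2 + |\nabla u(\cdot,0)|^2\right)dx,
$$
which tends to zero with $s$. Hence $\nabla\theta = 0$. On a ball where $A > 0$, equation (\ref{main-eq}) then shows that $\theta_t$ is constant. Only one Fourier coefficient of $u$ in $t$ is therefore non-zero on this ball. Each coefficient solves a linear stationary Schr\"odinger equation with a bounded potential. By unique continuation, the other coefficients vanish everywhere.
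\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-moving}]
There are countably many choices of $\ell$ and of the integer $1/\alpha$. By Lemmas \ref{lemma-smooth} and \ref{lemma-modulus} and Theorem \ref{theorem-standing}(ii), it suffices to show that $S = \{z : \partial_t|u|^2 \not\equiv 0\}$ is negligible. Suppose that it is not, and take $z \in O_1$.

The map $\Xi = (x \bmod 2\pi,|u|^2) : \Omega \to \T^N\times\R$ is proper over $\T^N\times(0,\infty)$. Its Jacobian $\partial_t|u|^2$ is not identically zero, so its image has interior points. By Sard's theorem, there is a small ball $D$ in the image whose preimage consists of finitely many sheets. Let $\xi_1,\dots,\xi_d : D \to \Omega$, $d \geq 1$, be the inverse branches, which we may assume to be smooth on $\bar D$. Write $\xi_j = (y^j,t^j) \in \R^N\times\R/\Z$. We choose a unit vector $e$ and shrink $D$ so that the pairs $(e\cdot y^j,t^j)$ are distinct at every point of $D$.

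For $\psi \in \cK_0(z)$, the image of the measure $\re(\bar u\psi)\,dx\,dt$ under $\Xi$ is zero, by (\ref{moments}) and the Stone--Weierstrass theorem. Therefore
\begin{equation}
\label{relation} \re\sum_{j=1}^dc_j\,(\psi\circ\xi_j) = 0 \;\; \mbox{on } D, \qquad c_j = \frac{\bar u}{|\partial_t|u|^2|}\circ\xi_j \neq 0 .
\end{equation}

For integers $m \geq 1$, the plane waves
$$
\phi_m = \exp\left(i\left(\tfrac12\beta\ell + r_me\right)\cdot y - 2\pi imt\right), \qquad r_m = \left(2\pi\beta m + \tfrac14\beta^2|\ell|^2\right)^{1/2},
$$
satisfy $(i\beta\partial_t+\Delta)\phi_m = 0$ on $\Omega$. Fix $a \in (0,\alpha)$ and $\gamma \in \{1,i\}$. The functions $g_m = \cL_z(\gamma\phi_m) = (Q-B_u)(\gamma\phi_m)$ belong to $H^{\infty}_{-a}$ and tend to zero weakly in $L^2_{-a}$. By (\ref{right-inverse}), $\cR_{z,a}g_m$ tends to zero weakly in $H^{1/8}_{-a^+}$, hence strongly in $L^2_{\rm loc}$. The functions $\gamma\phi_m - \cR_{z,a}g_m$ belong to $\cK(z)$. Their images under $\Theta_z$ tend to zero in the sense of distributions, and therefore in norm, because $\Theta_z$ has finite rank. Subtracting small combinations of finitely many fixed elements of $\cK(z)$, we obtain $\psi_m \in \cK_0(z)$ with $\psi_m - \gamma\phi_m \to 0$ in $L^2_{\rm loc}$. We insert $\psi_m$ into (\ref{relation}) for both values of $\gamma$ and conclude that
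\begin{equation}
\label{limit} \int_D\Big|\sum_{j=1}^dc_j\,(\phi_m\circ\xi_j)\Big|^2 \to 0 \qquad \mbox{as } m \to \infty .
\end{equation}

On the other hand, for real $p$ and $s$,
$$
\frac1M\sum_{m=1}^Me^{i(r_mp - 2\pi ms)} \to 0 \quad \mbox{as } M \to \infty, \quad \mbox{unless } p = 0 \mbox{ and } s \in \Z .
$$
For $s \notin \Z$ this follows by summation by parts, since $r_{m+1} - r_m \to 0$. For $s \in \Z$ and $p \neq 0$, comparison with an integral shows that the sum is $O(M^{1/2})$. By dominated convergence, the cross terms in (\ref{limit}) have zero mean in $m$. The mean of the integrals in (\ref{limit}) thus equals $\sum_j\int_D|c_j|^2 > 0$, a contradiction.
\end{proof}

\begin{remark}
{\rm An exceptional set is necessary in Theorem \ref{theorem-moving}. If $\sigma < 0$ and $W$ does not depend on $x_1$, Galilean transformations of a gap soliton travel along $x_1$ with any speed. The theorem does not cover velocities which are not parallel to a lattice vector. The restriction $N \leq 3$ enters only through the count of the set $Z$ in Lemma \ref{lemma-exponential}.}
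\end{remark}

\begin{thebibliography}{99}

\bibitem{Agmon} S. Agmon, ``Spectral properties of Schr\"odinger operators and scattering theory'', Ann. Scuola Norm. Sup. Pisa {\bf 2} (1975), 151--218.

\bibitem{AS} A. Agrachev and A. Sarychev, ``Navier--Stokes equations: controllability by means of low modes forcing'', J. Math. Fluid Mech. {\bf 7} (2005), 108--152.

\bibitem{BD} T. Bartsch and Y. Ding, ``On a nonlinear Schr\"odinger equation with periodic potential'', Math. Ann. {\bf 313} (1999), 15--37.

\bibitem{BDDT} W. Borrelli, E. Danesi, S. Dovetta, and L. Tentarelli, ``Dirac solitons in one-dimensional nonlinear Schr\"odinger equations'', arXiv:2512.24089.

\bibitem{CMYK} A. Champneys, B. Malomed, J. Yang, and D. Kaup, ``Embedded solitons: solitary waves in resonance with the linear spectrum'', Physica D {\bf 152--153} (2001), 340--354.

\bibitem{Denzler} J. Denzler, ``Nonpersistence of breather families for the perturbed sine Gordon equation'', Comm. Math. Phys. {\bf 158} (1993), 397--430.

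\bibitem{DPS09} T. Dohnal, D. Pelinovsky, and G. Schneider, ``Coupled-mode equations and gap solitons in a two-dimensional nonlinear elliptic problem with a separable periodic potential'', J. Nonlinear Sci. {\bf 19} (2009), 95--131.

\bibitem{DPS24} T. Dohnal, D. Pelinovsky, and G. Schneider, ``Traveling modulating pulse solutions with small tails for a nonlinear wave equation in periodic media'', arXiv:2304.06214.

\bibitem{DU} T. Dohnal and H. Uecker, ``Coupled mode equations and gap solitons for the 2D Gross--Pitaevskii equation with a non-separable periodic potential'', Physica D {\bf 238} (2009), 860--879.

\bibitem{GN} C. G\'erard and F. Nier, ``The Mourre theory for analytically fibered operators'', J. Funct. Anal. {\bf 152} (1998), 202--219.

\bibitem{GGSZ} O. Gomide, M. Guardia, T. Seara, and C. Zeng, ``On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting'', Invent. Math. {\bf 240} (2025).

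\bibitem{Henry} D. Henry, {\em Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations} (Cambridge University Press, 2005).

\bibitem{Hormander} L. H\"ormander, {\em The Analysis of Linear Partial Differential Operators I} (Springer, 1983).

\bibitem{KV} P. Kuchment and B. Vainberg, ``On absence of embedded eigenvalues for Schr\"odinger operators with perturbed periodic potentials'', Comm. Partial Differential Equations {\bf 25} (2000), 1809--1826.

\bibitem{Liu} W. Liu, ``Irreducibility of the Bloch variety for periodic Schr\"odinger operators in arbitrary dimension'', arXiv:2609.16763.

\bibitem{Pankov} A. Pankov, ``Periodic nonlinear Schr\"odinger equation with application to photonic crystals'', Milan J. Math. {\bf 73} (2005), 259--287.

\bibitem{PS} D. Pelinovsky and G. Schneider, ``Justification of the coupled-mode approximation for a nonlinear elliptic problem with a periodic potential'', Appl. Anal. {\bf 86} (2007), 1017--1036.

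\bibitem{PS08} D. Pelinovsky and G. Schneider, ``Moving gap solitons in periodic potentials'', Math. Methods Appl. Sci. {\bf 31} (2008), 1739--1760.

\bibitem{Sigal} I. M. Sigal, ``Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions'', Comm. Math. Phys. {\bf 153} (1993), 297--320.

\bibitem{Thomas} L. Thomas, ``Time dependent approach to scattering from impurities in a crystal'', Comm. Math. Phys. {\bf 33} (1973), 335--343.

\bibitem{Uhlenbeck} K. Uhlenbeck, ``Generic properties of eigenfunctions'', Amer. J. Math. {\bf 98} (1976), 1059--1078.

\bibitem{Yang} J. Yang, ``Fully localized two-dimensional embedded solitons'', arXiv:1010.5813.

\end{thebibliography}

\end{document}
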